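\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\CIc}{{\mathcal C}^\infty_{\rm c}}
\newcommand{\tM}{\widetilde M}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Op}{\operatorname{Op}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title[Semiclassical $L^p$ estimates and concave boundaries]
{Semiclassical $L^p$ estimates on manifolds with concave boundary}
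\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

This paper determines the compact manifolds with boundary on which quasimodes and spectral clusters obey the same $L^p$ bounds as on a closed manifold. The necessary and sufficient condition is a sign condition on the second fundamental form, with no nondegeneracy or finite type hypothesis. It is the same in all dimensions, and for the Dirichlet and Neumann problems. Under this condition we also prove Strichartz estimates without loss, in particular outside an arbitrary smooth convex obstacle.

We start from the case of a closed manifold $(M^n,g)$, $n\ge2$. If $\Pi_I$ is the spectral projection of $\sqrt{-\Delta_g}$, then by Sogge's theorem \cite{So}
\begin{equation}\label{eq:sogge}
\begin{gathered}
\Pi_{[\lambda,\lambda+1]}=\OO(\lambda^{\sigma(q)}):L^2(M)\longrightarrow L^q(M),\qquad \lambda\ge1,\quad 2\le q\le\infty,\\
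\sigma(q)=\max\Big\{\frac{n-1}2\Big(\frac12-\frac1q\Big),\ n\Big(\frac12-\frac1q\Big)-\frac12\Big\}.
\end{gathered}
\end{equation}
These bounds are optimal, and all of them follow from the one at $q=2(n+1)/(n-1)$. Koch, Tataru and Zworski \cite{KTZ} recast them as local estimates for $\OO(h)$ quasimodes, asked for the geometric conditions under which such estimates hold, and analysed the loss caused by turning points.

A boundary can cause a similar loss. Grieser \cite{Gr} observed that the whispering gallery modes of the disc violate \eqref{eq:sogge}, and Smith and Sogge \cite{SS2} proved that in dimension two nothing worse can happen. On the positive side, \eqref{eq:sogge} holds for the Dirichlet problem when the boundary is \emph{strictly} geodesically concave. This was shown in \cite{Gr} for $n=2$ and by Smith and Sogge \cite{SS1} in general, together with Strichartz estimates for the wave equation. Ivanovici \cite{Iv} treated the Schr\"odinger equation. These proofs use the Melrose--Taylor parametrix, which requires simple tangency of all glancing rays. Blair \cite{Bl} gave a different approach to the strictly concave case, through energy estimates in thin collars, which also applies to the Neumann problem. A totally geodesic boundary can be removed by doubling and the result of \cite{Sm}, and polygons are treated in \cite{BFM}. See \cite{Ch} for a recent account. To our knowledge, for a general concave boundary with vanishing principal curvatures the only available estimates were those valid for all boundaries \cite{SS2,BSS}. They lose derivatives or exclude a range of exponents.

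Let now $M$ be compact with smooth boundary $Y$. Let $r$ be the distance to $Y$. In normal coordinates $(r,x')$ we have $|\xi|_g^2=\xi_r^2+\gamma(r,x',\xi')$, and we put
\begin{equation}\label{eq:kappa}
\kappa(x',\xi')=-\partial_r\gamma(0,x',\xi').
\end{equation}
This quadratic form is twice the second fundamental form. We call the boundary \emph{concave} if $\kappa\ge0$ on $T^*Y$. The exterior of any smooth convex body has concave boundary. We write
\[ P=-h^2\Delta_g, \]
with domain $\DD\subset H^2(M)$ given by either the Dirichlet or the Neumann condition.

\begin{thm}\label{th:1}
If the boundary is concave then, for small $h$ and all $u\in\DD$,
\begin{equation}\label{eq:th1}
\|u\|_p\le Ch^{-\frac1p}\Big(\|u\|_2+\frac1h\|(P-1)u\|_2\Big),\qquad p=\frac{2(n+1)}{n-1}.
\end{equation}
If it is not concave, there are $u=u(h)\in\DD$ with $\|u\|_2=1$, $(P-1)u=\OO_{L^2}(h)$, and
\begin{equation}\label{eq:gal}
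\|u\|_q\ge c\,h^{-(\frac{n-1}2+\frac16)(\frac12-\frac1q)},\qquad 2\le q\le\infty .
\end{equation}
\end{thm}

\noindent{\bf Remark.} The new statement is \eqref{eq:th1}. The form $\kappa$ may change rank and may vanish to infinite order. The functions in \eqref{eq:gal} are the familiar gallery modes \cite{Gr,SS2}, and we include their construction to show that one negative direction of $\kappa$ is enough.

\begin{cor}\label{cor:1}
For either boundary condition the following are equivalent:
\begin{enumerate}
\item the boundary is concave;
\item \eqref{eq:sogge} holds for all $2\le q\le\infty$;
\item \eqref{eq:sogge} holds for one $q$ with $2<q\le 2(n+1)/(n-1)$.
\end{enumerate}
\end{cor}

Together with \cite{SS2}, Theorem \ref{th:1} gives the optimal exponent for spectral clusters on \emph{each} compact surface with smooth boundary. It is $\sigma(q)$ if the boundary is concave, and $\max\{\frac23(\frac12-\frac1q),\sigma(q)\}$ otherwise.

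In the next result $\ell=1$ corresponds to the semiclassical Schr\"odinger equation and $\ell=2$ to the wave equation.

\begin{thm}\label{th:2}
Suppose that the boundary is concave. Let $\ell\in\{1,2\}$, $d=n+1-\ell$, and
\[ 2<p\le\infty,\qquad 2\le q<\infty,\qquad \frac2p+\frac dq\le\frac d2 .\]
Then for either boundary condition, small $h$, and $u_0=\one_{[1/2,2]}(P)u_0$,
\begin{equation}\label{eq:th2}
\|e^{itP^{1/\ell}/h}u_0\|_{L^p([0,1];L^q(M))}\le Ch^{\frac1p-n(\frac12-\frac1q)}\|u_0\|_2 .
\end{equation}
\end{thm}

\begin{cor}\label{cor:2}
Let $\Omega\subset\RR^n$, $n\ge3$, be the complement of a compact convex body with smooth boundary, and let $\Delta_D$ be its Dirichlet Laplacian. Then
\[ \|e^{it\Delta_D}u_0\|_{L^p(\RR;L^q(\Omega))}\le C\|u_0\|_2,\qquad \frac2p+\frac nq=\frac n2,\quad p>2 .\]
\end{cor}

This removes strict convexity from the result of \cite{Iv}. We do not reach the endpoint $p=2$, and we do not treat nonsmooth obstacles.

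The proofs use no boundary parametrix. Near a concave boundary a ray is reflected at most once in a short time, and we turn this fact into an $L^2$ estimate (Theorem \ref{th:3}). Let $A$ be the generator of dilations in $r$. The commutator of $P$ with $\arctan(A/4)$ is essentially positive and counts reflections at all angles simultaneously. Hence there is no sum over dyadic layers, which is the source of the logarithm in \cite[Sect.7]{KTZ}. We also need a companion estimate for waves which cross $Y$ freely. That one is reduced to a Bessel inequality for wave packets leaving an \emph{arbitrary} convex curve in $1+1$ dimensions (Sect.\ref{s:wp}), and its uniformity makes the order of vanishing of $\kappa$ irrelevant. The two estimates allow us to transfer $L^p$ bounds from a closed manifold.

Several ingredients have precedents. Bounded monotone functions of a dilation generator were used by Soffer \cite{Sof}, and the sign of the commutator with normal dilations underlies complex scaling outside convex obstacles \cite{SZ}. The passage from smoothing estimates in the sense of Kato \cite{Ka} to Strichartz estimates goes back to \cite{ST,RS}. The treatment of \eqref{eq:th1} as a Strichartz estimate in a space variable is taken from \cite{KTZ}; see also \cite{MSS}.

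Here are three illustrations.

\medskip\noindent{\bf Example 1.}
Corollary \ref{cor:2} applies outside $\{x_1^4+\dots+x_n^4\le1\}$, and outside a cube or a finite cylinder whose edges are rounded smoothly and convexly. In the last two cases there are rays which travel along the boundary and leave it with contact of infinite order.

\medskip\noindent{\bf Example 2.}
If $V<0$ is smooth, then $-h^2\Delta_g+V$ and $-h^2\Delta_{|V|g}-1$ have the same $\OO(h)$ quasimodes. So \eqref{eq:th1} holds with $P+V$ in place of $P-1$ if and only if $\kappa\ge\partial_rV$ on the glancing set $\{\gamma+V=0\}\subset T^*Y$. A convex wall is thus allowed when the force is sufficiently repulsive.

\medskip\noindent{\bf Example 3.}
If $w(0)=0$ then $w/r=(iA+\frac12)^{-1}\partial_rw$. Theorem \ref{th:3} therefore shows that, for a concave boundary, normalized Dirichlet eigenfunctions with eigenvalue $\lambda^2$ satisfy $\|u/r\|_2\le C\lambda^{1/2}$. Hardy's inequality gives only $C\lambda$, and for gallery modes the norm has size $\lambda^{2/3}$.

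\section{Review of semiclassical analysis near the boundary}\label{s:rev}

In this section we fix notation, recall the tools we need, and put the equation in a model form. For the pseudodifferential calculus we refer to \cite{Zw}. Throughout, $h$ is small, $E\in[1/8,8]$, and constants are independent of both. Inner products are linear in the first argument, $D=-i\partial$, $\la a\ra=(1+a^2)^{1/2}$, and $H_h^s$ are the semiclassical Sobolev spaces. The boundary is concave unless stated otherwise.

We embed $(M,g)$ in a closed manifold $(\tM,g)$ of the same dimension and write $P=-h^2\Delta_g$ there too. We refer to $u\in\DD$ as the \emph{boundary case} and to $u\in H^2(\tM)$ as the \emph{free case}. In both cases we put
\[ N_E(u)=\|u\|_2+h^{-1}\|(P-E)u\|_2, \]
with norms over $M$ and $\tM$ respectively. By elliptic regularity $\|u\|_{H^2_h}\le CN_E(u)$. The usual heat kernel bounds \cite{Da} give
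\begin{equation}\label{eq:heat}
e^{-P}=\OO(h^{-n(1/p-1/q)}):L^p(M)\to L^q(M),\qquad1\le p\le q\le\infty .
\end{equation}

Take a collar $|r|\le r_0$ in $\tM$ on which $\gamma(r,\cdot)\ge\gamma(0,\cdot)/2$. There the volume form is $\varrho\,dr\,dS$, and we extend $\varrho$ smoothly to $\tM$. Functions on the collar are regarded as functions of $r$ with values in $\HH=L^2(Y,dS)$. Let $Q(r)$ be the selfadjoint operator on $\HH$ with quadratic form $\int\gamma(r,x',h\,du)\,dS$. Then
\begin{equation}\label{eq:P}
P=(hD_r)^2+Q(r)+hP_1,\qquad Q'(0)=-S^*S,\qquad S=\kappa^{1/2}h\,d_{x'} .
\end{equation}
Here $P_1$ is $h$ times a smooth vector field, and $\kappa^{1/2}(x')$ is the nonnegative square root of the matrix of $\kappa$. We use only that it is bounded.

The following lemma is due to Christ and Kiselev \cite{CK}.

\begin{lem}\label{l:CK}
Let $I$ be a bounded interval, and let $K(t,s)$ be a bounded, strongly measurable family of operators between Banach spaces $X_1$ and $X_2$. If $G\mapsto\int_IK(t,s)G(s)ds$ maps $L^2(I;X_1)$ to $L^p(I;X_2)$ with norm $C_0$, and $p>2$, then $G\mapsto\int_{s<t}K(t,s)G(s)ds$ has norm at most $C_pC_0$.
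\end{lem}

We also use the wave packet transform of \cite{CF}.

\begin{lem}\label{l:T}
There are a measure space $\Gamma$ and isometries $T=T_h:\HH\to L^2(\Gamma)$ with the following property. If $a_t\ge0$, $0\le t\le1$, is a smooth family in $\CIc(T^*Y)$, then
\[ T\Op_h(a_t)=a_t^\Gamma\,T+\OO_{\HH\to L^2(\Gamma)}(h^{1/2}),\]
where the $a_t^\Gamma\ge0$ are bounded functions on $\Gamma$, continuous in $t$.
\end{lem}

\begin{proof}
On $\RR^{n-1}$ the FBI transform $T_0$ is an isometry with $T_0^*aT_0=\Op_h(a)+\OO(h)$ for $a\in S(1)$. Expanding the square gives $\|(T_0\Op_h(a)-aT_0)u\|^2\le Ch\|u\|^2$. On $Y$ we apply $T_0$ in charts to the half densities $\theta_iu$, where $\sum\theta_i^2=1$. Thus $\Gamma$ is a finite union of copies of $T^*\RR^{n-1}$, and on the $i$th copy $a_t^\Gamma$ is $a_t$ times a nonnegative cutoff equal to one near $\supp\theta_i$.
\end{proof}

On $L^2(\RR_+;\HH)$ we consider the selfadjoint operator
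\[ A=\tfrac12(rD_r+D_rr),\qquad e^{isA}w(r)=e^{s/2}w(e^sr).\]
It commutes with operators acting in $\HH$, and is unchanged when $r$ is rescaled.

\begin{lem}\label{l:A}
Let $f$ be bounded and holomorphic in $|\Im z|<3$, and let $w\in H^2(\RR_+;\HH)$ have bounded support. Then $f(A)w\in H^2$ and
\[ \begin{gathered}\partial_rf(A)w=f(A-i)\partial_rw,\qquad r^{\frac12}f(A)w=f(A+\tfrac i2)r^{\frac12}w,\\ (f(A)w)(0)=f(-\tfrac i2)w(0).\end{gathered}\]
\end{lem}

\begin{proof}
We have $f(z)e^{-\epsilon z^2}=\int f^\epsilon(s)e^{isz}ds$ with $|f^\epsilon(s)|\le C_\epsilon e^{-2.9|s|}$. For these functions the identities, and also $\partial_r^2f(A)=f(A-2i)\partial_r^2$, follow from the formula for $e^{isA}$. Now let $\epsilon\to0$ and use the spectral theorem.
\end{proof}

We now pass to the variable $y=h^{-1/2}r$. Fix $\zeta\in\CIc((-r_0,r_0))$ equal to one near $0$. Modify $Q(r)$ outside $\supp\zeta$ so that it is smooth on $\RR$ and constant for large $|r|$. Choose real $\varphi_0,\varphi_1\in\CIc(\RR)$ with $\varphi_0=1$ on $[0,20]$ and $\varphi_1=1$ on $\supp\varphi_0$. The operators $\Phi_i=\varphi_i(Q(0))$ are semiclassical pseudodifferential operators on $Y$. Put
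\[ W(y)=h^{-1}\big(\Phi_1Q(h^{1/2}y)\Phi_1-E\big).\]
These are bounded selfadjoint operators on $\HH$ which commute with complex conjugation, and
\begin{equation}\label{eq:W}
k:=-W'(0)=h^{-1/2}\Phi_1S^*S\Phi_1\ge0,\qquad \|W''(y)\|\le C_1 .
\end{equation}

\begin{lem}\label{l:red}
In both cases put $u^\sharp=(1-\Phi_0)\zeta u$ and $U(y)=h^{1/4}(\Phi_0\zeta u)(h^{1/2}y)$. Then
\[ h^{-1}\|u^\sharp\|_{H^1_h}+\|U\|+\|(D_y^2+W)U\|\le CN_E(u).\]
The norms are taken over $\RR_+$ in the boundary case and over $\RR$ in the free case.
\end{lem}

\begin{proof}
Let $L=(hD_r)^2+Q(r)-E$. The commutators of $L$ with $\zeta$ and $\Phi_0\zeta$ are $\OO(h):H_h^2\to L^2$. Hence $Lu^\sharp$ and $L\Phi_0\zeta u$ are $\OO_{L^2}(hN_E(u))$. Applying $\Phi_1$ to the second function gives the bound for $U$. The function $u^\sharp$ satisfies the boundary condition, if there is one, and
\[ \la Q(r)u^\sharp,u^\sharp\ra\ge\tfrac12\la Q(0)u^\sharp,u^\sharp\ra\ge10\|u^\sharp\|^2 .\]
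Since $E\le8$ we get $\la Lu^\sharp,u^\sharp\ra\ge c\|u^\sharp\|_{H^1_h}^2$, which gives the bound for $u^\sharp$.
\end{proof}

\section{Flux estimates in the boundary layer}\label{s:flux}

In this section we localize to the layer $|y|\le C$, where $W$ can be replaced by its linear part. The error made by the cutoff is controlled by a local smoothing estimate. We prove it with a commutant of the type used in \cite{Do}. The point is that the constant does not depend on $W(0)$ or on the size of $k$.

\begin{prop}\label{p:flux}
Let $y_0\in\RR$ and $\chi\in\CIc((y_0,\infty))$. If $U\in H^2((y_0,\infty);\HH)$ vanishes for large $y$, then
\[ \|\chi U\|_{H^{1/2}(\RR;\HH)}\le C\big(\|U\|+\|(D_y^2+W)U\|\big),\]
where $C$ depends only on $y_0$, $\chi$, and the constant $C_1$ in \eqref{eq:W}.
\end{prop}

\begin{proof}
We first make the force repulsive in all of $y>0$. Let $\mu=2C_1$, $0\le t\le t_0=(4\mu)^{-1/2}$, and $U_t=e^{i\mu ty^2/2}U$. With $F=(D_y^2+W)U$ we have $(D_t+H_t)U_t=e^{i\mu ty^2/2}F$, where
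\[ H_t=D_y^2-\mu t(yD_y+D_yy)+W_t,\qquad W_t=W-(\mu/2-\mu^2t^2)y^2 .\]
By \eqref{eq:W},
\begin{equation}\label{eq:Wt}
\|W_t''\|\le C,\qquad -W_t'(y)\ge-C\max(-y,0).
\end{equation}

Let $\theta$ be smooth and nondecreasing, zero near $(-\infty,y_0]$, constant for large $y$, and such that $\theta\theta'>0$ on $\supp\chi$. Let $b$ be odd, with $b'=\beta^2$ for a real, even, nonzero $\beta\in\CIc(\RR)$. We commute $H_t$ with the bounded selfadjoint operator $G=\theta\,b(D_y)\,\theta$.

The scalar first order operator $i[D_y^2,G]$ has principal symbol $4\theta\theta'\eta b(\eta)\ge0$. The sharp G{\aa}rding inequality gives
\[ \la i[D_y^2,G]U_t,U_t\ra\ge c\|\chi U_t\|^2_{H^{1/2}}-C\|U\|^2 .\]
The operator $[yD_y,G]$ is bounded, because $y\theta'$ and $\eta b'$ are. Let $\check\beta$ be the convolution kernel of $\beta(D_y)$. The kernel of $i[W_t,b(D_y)]+\beta(D_y)W_t'\beta(D_y)$ is
\[ \int\check\beta(y-z)\Big(W_t'(z)-\frac{W_t(y)-W_t(y')}{y-y'}\Big)\check\beta(z-y')\,dz .\]
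The middle factor has norm at most $C(|y-z|+|z-y'|)$, so this operator is bounded. The operator $\max(-y,0)^{1/2}\beta(D_y)\theta$ is bounded as well, and \eqref{eq:Wt} shows that $i[W_t,G]\ge-C$. Altogether,
\[ \frac d{dt}\la GU_t,U_t\ra\ge c\|\chi U_t\|^2_{H^{1/2}}-C(\|U\|^2+\|F\|^2).\]
We integrate over $[0,t_0]$ and use $\|\chi U\|_{H^{1/2}}\le C\|\chi U_t\|_{H^{1/2}}$.
\end{proof}

Let $\chi\in\CIc(\RR)$ be equal to one near $0$, let $U$ be as in Lemma \ref{l:red}, and put $w=\chi U$. By \eqref{eq:W} and the proposition, in both cases
\begin{equation}\label{eq:w}
\begin{gathered}
(D_y^2+W(0)-ky)w=F,\qquad F=F_0-2\partial_y(\chi'U),\\
\|w\|+\|F_0\|+\|\chi'U\|_{H^{1/2}}\le CN_E(u).
\end{gathered}
\end{equation}

\section{Wave packet estimates in dimension one}\label{s:wp}

In this section $k(t)\ge0$ is an arbitrary continuous scalar function on $[0,1]$, and no constant depends on it. We study $D_t+D_y^2-k(t)y$. This is the free Schr\"odinger operator in a frame which follows a convex curve in space-time. We consider wave packets
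\begin{equation}\label{eq:ej}
e_j(y)=2^{j/2}\psi_j(2^jy),\qquad |\psi_j(y)|\le\la y\ra^{-4},\qquad \supp\hat\psi_j\subset[\tfrac12,2].
\end{equation}

\begin{prop}\label{p:1d}
Suppose that $w\in C^1([0,1];H^2(\RR))$ is supported in $|y|\le y_1$ and that $(D_t+D_y^2-k(t)y)w=F$. Then
\[ \sum_{j\ge3}4^j\int_0^1|\la w(t),e_j\ra|^2dt\le C(y_1)\Big(\|w(1)\|^2+\int_0^1\|F(t)\|^2_{H^{-1/2}}dt\Big).\]
\end{prop}

The $j$th term measures the mass which leaves $y=0$ with speed about $2^j$, and the difficulty lies in the sum over $j$. Let $\UU(t,s)$ be the unitary propagator and $\nu(t)=\int_0^tk$. Then
\begin{equation}\label{eq:prop}
\widehat{\UU(t,s)f}\big(\eta+\nu(t)-\nu(s)\big)=e^{-i\phi(\eta)}\hat f(\eta),\qquad \phi(\eta)=\int_s^t(\eta+\nu(\tau)-\nu(s))^2d\tau .
\end{equation}
The main step is the following bound for the Gram matrix.

\begin{lem}\label{l:gram}
Let $e_j$ and $e_j'$ be two families as in \eqref{eq:ej}, with $[\frac12,2]$ replaced by $[\frac14,4]$. Then
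\[ \sum_{j,l}2^{j+l}\iint_{0<s<t<1}|a_j(s)a_l(t)|\,|\la\UU(t,s)e_j,e_l'\ra|\,ds\,dt\le C\sum_j\int_0^1|a_j|^2dt .\]
\end{lem}

\begin{proof}
We may assume that $j$ and $l$ range over a finite set. For $\omega=(s,j)$ put
\[ V_\omega(t)=2^j+\nu(t)-\nu(s),\qquad d_\omega(t)=\int_s^tV_\omega(\tau)d\tau .\]
The function $V_\omega$ is nondecreasing on $[0,1]$. By \eqref{eq:prop}, the inner product is
\[ \frac{2^{-(j+l)/2}}{2\pi}\int e^{-i\phi(\eta)}\hat\psi_j(2^{-j}\eta)\,\overline{\hat\psi_l'\big(2^{-l}(\eta+\nu(t)-\nu(s))\big)}\,d\eta ,\]
where $\psi_l'$ is the profile of $e_l'$. For $t>s$ it vanishes unless
\begin{equation}\label{eq:Vl}
2^{l-4}\le V_\omega(t)\le2^{l+4},
\end{equation}
and then $l\ge j-4$. In the variable $2^{-j}\eta$ the amplitude is bounded in $C^2$. The phase is quadratic, with first derivative at least $2^jd_\omega(t)/2$ and second derivative at most $2^{j+1}d_\omega(t)$. Two integrations by parts give
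\[ |\la\UU(t,s)e_j,e_l'\ra|\le C2^{(j-l)/2}\la2^jd_\omega(t)\ra^{-2}.\]

For $R=1,2,4,\dots$ define the intervals
\[ J_\omega=\{t\in[s,1]:d_\omega(t)\le R2^{-j}\},\qquad\text{so that } |J_\omega|\le R4^{-j}.\]
Let $\KK(\omega;t,l)=2^{(j-l)/2}$ if $t\in J_\omega$ and \eqref{eq:Vl} holds, and $\KK=0$ otherwise. Give the set of pairs $(s,j)$ the measure $d\mu=4^jds$. It suffices to show that $\KK$ has norm $\OO(R)$ on $L^2(\mu)$. Indeed, we can then apply this to the function $2^{-j}|a_j(s)|$ and sum over $R$ with the weights $R^{-2}$.

The part of $\KK$ with $l\le j+5$ has norm $\OO(R)$ by Schur's test. So let $\KK$ be restricted to $l\ge j+6$. We apply Schur's test to $\KK\KK^*$. For $\omega=(s,j)$ and $\omega'=(s',j')$ with $j\le j'$, \eqref{eq:Vl} gives
\begin{equation}\label{eq:KK}
\KK\KK^*(\omega,\omega')\le C2^{(j+j')/2}\int_{J_{\omega'}}V_{\omega'}(t)\,dt\le CR\,2^{-(j'-j)/2}.
\end{equation}
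The left side is zero unless there is $t\in J_\omega\cap J_{\omega'}$ with
\begin{equation}\label{eq:meet}
V_\omega(t)\ge4\cdot2^{j'},\qquad V_{\omega'}(t)\ge4\cdot2^{j'},\qquad V_\omega(t)\le2^8V_{\omega'}(t).
\end{equation}
For fixed $\omega'$ and $j$ this forces $|s-s'|\le R4^{-j}$, so the admissible $s$ have $\mu$-measure at most $2R$.

Now fix $\omega$ and $j'$. We claim that the admissible $s'$ have $\mu$-measure $\OO(R(1+j'-j))$. Put $\beta=(1-2^{-9})^{-1}$, and let $t_i$ be the first time at which $V_\omega\ge\beta^i2^{j'}$, if there is one. These times do not depend on $s'$. If \eqref{eq:meet} holds, then
\[ V_\omega(t)-V_\omega(s')=V_{\omega'}(t)-2^{j'}\ge\tfrac34V_{\omega'}(t)\ge2^{-9}V_\omega(t),\]
that is, $V_\omega(s')\le V_\omega(t)/\beta$. Hence $V_\omega(s')<\beta^i2^{j'}\le V_\omega(t)$ for some $i\ge1$. For this $i$ we have $\max(s,s')<t_i\le t$, and therefore
\[ t_i\in J_\omega,\qquad |s'-t_i|\le R4^{-j'} .\]
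There are $\OO(1+j'-j)$ values of $i$ with $\beta^i<2^{j'-j}$. For any other $i$ we have $V_\omega\ge2^{2j'-j}$ after $t_i$, so
\[ \max J_\omega-t_i\le R2^{-j}\,2^{j-2j'}=R4^{-j'} .\]
Thus $s'$ is within $2R4^{-j'}$ of one of $\OO(1+j'-j)$ points, which proves the claim.

Together with \eqref{eq:KK}, the two measure bounds show that the row integrals of the symmetric kernel $\KK\KK^*$ are at most $CR^2\sum_{m\ge0}(1+m)2^{-m/2}$. Hence $\|\KK\|\le CR$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:1d}]
Restrict $j\ge3$ to a finite set, and put
\[ a_j(t)=2^j\la w(t),e_j\ra,\quad \Psi(t)=\sum_j2^ja_j(t)e_j,\quad Z(t)=\int_0^t\UU(t,s)\Psi(s)ds .\]
The quantity to be estimated is $\|a\|^2=\sum_j\int_0^1|a_j|^2dt$. Differentiating $\la w,Z\ra$ gives
\begin{equation}\label{eq:dual}
\|a\|^2=\int_0^1\la w,\Psi\ra dt=\la w(1),Z(1)\ra-i\int_0^1\la F,Z\ra dt .
\end{equation}
Choose a real Schwartz function $b$ with $\supp\hat b\subset[-1,1]$ and $b>0$ on $[-y_1,y_1]$, and let $\Theta(y)=1+\int_{-\infty}^yb^2$. Then
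\[ \frac d{dt}\la\Theta Z,Z\ra=2\la D_y(bZ),bZ\ra+2\Re\la Z,\Theta\Psi\ra .\]
Since $k\ge0$, the Fourier transform of $bZ(t)$ is supported in $[3,\infty)$. The first term on the right therefore dominates $\|bZ\|^2_{H^{1/2}}$. The function $\Theta$ is bounded and $\supp\hat\Theta\subset[-2,2]$. So, up to a constant factor, $e_l'=\Theta e_l$, $l\ge3$, is allowed in Lemma \ref{l:gram}, and the integral of the second term is $\OO(\|a\|^2)$. We conclude that
\[ \|Z(1)\|^2+\int_0^1\|bZ\|_{H^{1/2}}^2dt\le C\|a\|^2 .\]
As $|\la F,Z\ra|\le C\|F\|_{H^{-1/2}}\|bZ\|_{H^{1/2}}$, the proposition follows from \eqref{eq:dual}.
\end{proof}

\section{Smoothing estimates in the concave case}\label{s:sm}

In this section we prove the $L^2$ estimates on which the paper rests, and use them to intertwine the boundary problem with the free one. We write $\chi_h=\chi(r/h^{1/2})$. Norms involving $A$ are those of $L^2(\RR_+;\HH)$.

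\begin{thm}\label{th:3}
Let $\chi\in\CIc(\RR)$ be equal to one near $0$. For $u\in\DD$,
\begin{equation}\label{eq:sm1}
h^{\frac12}\|\la A\ra^{-1}\partial_r(\chi_hu)\|+h^{-\frac12}\|\la A\ra^{-1}r^{\frac12}S\chi_hu\|\le CN_E(u).
\end{equation}
For $u\in H^2(\tM)$,
\begin{equation}\label{eq:sm2}
h^{\frac12}\|\la A\ra^{-1}\partial_r(\chi_hu)\|+h^{-\frac12}\|A\la A\ra^{-2}r^{\frac12}S\chi_hu\|\le CN_E(u).
\end{equation}
\end{thm}

The proof uses two lemmas. In both, $w=\chi U$ is as in \eqref{eq:w}, $w'=\partial_yw$, $z=y^{1/2}k^{1/2}w$, and $N=N_E(u)$. We put $\tau(a)=\arctan(a/4)$.

\begin{lem}\label{l:comm}
Let $f$ be a polynomial in $\tau$ with real coefficients, and let $f_\sigma(a)=\Im f(a+i\sigma)$. In the free case assume that $f(i/2)=0$. Then
\[ \la f_1(A)w',w'\ra+\la f_{1/2}(A)z,z\ra\le CN^2 .\]
\end{lem}

\begin{proof}
We pair \eqref{eq:w} with $f(A)w$ on $\RR_+$. By Lemma \ref{l:A},
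\[ \begin{split}
\la D_y^2w,f(A)w\ra&=f(i/2)\la w'(0),w(0)\ra_\HH+\la f(A+i)w',w'\ra,\\
\la-kyw,f(A)w\ra&=-\la f(A-i/2)z,z\ra ,
\end{split}\]
while $\la W(0)w,f(A)w\ra$ is real. The boundary term vanishes, either by the boundary condition or because $f(i/2)=0$. Thus the left side in the lemma equals $\Im\la F,f(A)w\ra$.

The contribution of $F_0$ is $\OO(N^2)$. For the other part of $F$ take $\chi_1,\chi_2\in\CIc((0,\infty))$ with $\chi_1=1$ near $\RR_+\cap\supp\chi'$ and $\chi_2=1$ near $\supp\chi_1$. In the variable $\log y$, $f(A)$ is a Fourier multiplier whose symbol has order zero. It is bounded on $H^{1/2}$ and pseudolocal, so Proposition \ref{p:flux} gives
\[ \|\chi_1f(A)w\|_{H^{1/2}}\le C(\|\chi_2w\|_{H^{1/2}}+\|w\|)\le CN .\]
Since $\|\partial_y(\chi'U)\|_{H^{-1/2}}\le CN$, the lemma follows.
\end{proof}

\begin{lem}\label{l:free}
In the free case $\|e^{-A^2}w'\|\le CN$.
\end{lem}

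\begin{proof}
By Egorov's theorem on $Y$, uniformly for $0\le t\le1$,
\[ e^{itW(0)}ke^{-itW(0)}=h^{-1/2}\big(\Op_h(\kappa_t)+\OO(h)\big),\qquad 0\le\kappa_t\in\CIc(T^*Y).\]
Lemma \ref{l:T} then gives $Te^{itW(0)}k=h^{-1/2}\kappa_t^\Gamma\,Te^{itW(0)}+\OO(1)$. Put $w_t=Te^{itW(0)}w$. As $y$ is bounded on $\supp w$, \eqref{eq:w} becomes
\[ \big(D_t+D_y^2-h^{-1/2}\kappa_t^\Gamma\,y\big)w_t=F_t,\qquad\|F_t\|_{H^{-1/2}(\RR;L^2(\Gamma))}\le CN .\]
At each point of $\Gamma$ this is the equation of Proposition \ref{p:1d}. We apply that proposition, integrate over $\Gamma$, and use that $Te^{itW(0)}$ is an isometry. For every family \eqref{eq:ej} this gives
\[ \sum_{j\ge3}4^j\Big\|\int w\,\bar e_j\,dy\Big\|_\HH^2\le CN^2 .\]
The same holds for $\bar w$, which solves an equation of the same form. For $j<3$ the bound is trivial. Let $c_j$ be the supremum of $2^j(\|\int w\bar e_j\|_\HH+\|\int we_j\|_\HH)$ over all $\psi_j$ allowed in \eqref{eq:ej}. The $\psi_j$ may be chosen independently, so $\sum_{j\in\ZZ}c_j^2\le CN^2$.

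Writing $e^{-A^2}$ as a Gaussian average of $e^{isA}$, we get $e^{-A^2}w'(y)=\int\rho(\sigma)w'(\sigma y)d\sigma$, with a Schwartz function $\rho$ supported in $[0,\infty)$. Hence
\[ e^{-A^2}w'(y)=\frac1y\int\rho_1(y\eta)\hat w(\eta)d\eta,\qquad y>0,\]
where $\rho_1$ is a Schwartz function with $\rho_1(0)=0$. We decompose dyadically in $\eta$. The piece of $\rho_1(y\eta)$ with $\pm\eta\sim2^j$ has the form $\hat\psi(\pm2^{-j}\eta)$, with $\psi$ as in \eqref{eq:ej}, times a factor $\OO(\min(2^jy,2^{-j}y^{-1}))$. Therefore
\[ y^{1/2}\|e^{-A^2}w'(y)\|_\HH\le C\sum_j\min(2^jy,2^{-j}y^{-1})^{1/2}c_j .\]
We square, apply the Cauchy--Schwarz inequality, and integrate with respect to $dy/y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3}]
By Lemma \ref{l:red}, $u^\sharp$ contributes at most $Ch^{-1/2}\|u^\sharp\|_{H^1_h}\le CN$. Also $\|k^{1/2}\Phi_0v\|=h^{-1/4}\|S\Phi_0v\|$ for $v\in\HH$. After rescaling we thus have to bound $\la A\ra^{-1}w'$ in both cases, $\la A\ra^{-1}z$ in the boundary case, and $A\la A\ra^{-2}z$ in the free case.

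For $\sigma=\frac12,1$ we have $\tau(a+i\sigma)=\alpha_\sigma(a)+i\beta_\sigma(a)$, where
\[ \alpha_\sigma=\frac12\Big(\arctan\frac a{4-\sigma}+\arctan\frac a{4+\sigma}\Big),\qquad \beta_\sigma=\frac14\log\frac{a^2+(4+\sigma)^2}{a^2+(4-\sigma)^2}.\]
In particular $|\alpha_\sigma|\simeq|a|/\la a\ra$ and $\beta_\sigma\simeq\la a\ra^{-2}$. Lemma \ref{l:comm} with $f=\tau$ proves \eqref{eq:sm1}.

In the free case we take $f=\tau^3+b_0^2\tau$, where $b_0=\beta_{1/2}(0)=\max\beta_{1/2}$. Then $f(i/2)=0$ and $f_\sigma=\beta_\sigma(3\alpha_\sigma^2+b_0^2-\beta_\sigma^2)$. It follows that
\[ f_{1/2}(a)\ge c\,a^2\la a\ra^{-4},\qquad f_1(a)\ge c\la a\ra^{-2}-Ce^{-2a^2},\]
the second because $f_1\simeq\la a\ra^{-2}$ outside a compact set. Lemmas \ref{l:comm} and \ref{l:free} now give \eqref{eq:sm2}.
\end{proof}

From now on $\chi\in\CIc((-2,2))$ equals one on $[-1,1]$, and $\tilde\chi\in\CIc(\RR)$ equals one near $[-4,4]$. Both are real. For $v\in H^1(\tM)$ we define
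\begin{equation}\label{eq:B}
Bv=\Big(v,\ h^{\frac12}\la A\ra^{-1}\partial_r(\tilde\chi_h\varrho v),\ h^{-\frac12}A\la A\ra^{-2}r^{\frac12}S\tilde\chi_h\varrho v\Big).
\end{equation}
The first component lies in $L^2(\tM)$, and the other two in $L^2$ spaces over $\RR_+\times Y$. Since $N_E(\varrho v)\le CN_E(v)$, we have
\begin{equation}\label{eq:Bb}
\|Bv\|\le CN_E(v),\qquad \|Bv\|\le Ch^{-1/2}\|v\|_{H^1_h}.
\end{equation}
The first bound is \eqref{eq:sm2} and the second is immediate. We take the adjoint $B^*$ with respect to the Riemannian volume on $\tM$.

\begin{prop}\label{p:int}
For $i=1,2$ there are linear operators $J_i$, $R_i$, $B_i$, independent of $E$, such that $J_i\DD\subset H^2(\tM)$,
\[ J_i=\OO(1):L^2(M)\to L^2(\tM),\qquad R_i=\OO(1):L^q(\tM)\to L^q(M)\]
for $1<q<\infty$, and for all $u\in\DD$
\begin{equation}\label{eq:int}
\begin{gathered}
u=R_1J_1u+R_2J_2u,\\
(PJ_i-J_iP)u=hB^*B_iu,\qquad\|B_iu\|\le CN_E(u).
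\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
Choose a real even $\check m\in\CIc((-\log2,\log2))$ such that $m_1(a)=\int\check m(s)e^{isa}ds$ satisfies $m_1(i/2)=m_1(3i/2)=1$. This is possible because $\cosh(s/2)$ and $\cosh(3s/2)$ are linearly independent. Put $m_2(a)=(a^2+\frac14)(a^2+\frac94)m_1(a)$, and
\[ J_1u=u-m_1(A)\chi_hu,\qquad J_2u=-m_2(A)\chi_hu,\]
extended by zero to $\tM$. The functions $m_i(A)\chi_hu$ are supported in $r\le4h^{1/2}$, and $m_i(A)\chi_h$ is uniformly bounded on $L^2$ and on $H^2_h$. By Lemma \ref{l:A}, both $J_iu$ and $\partial_rJ_iu$ vanish on $Y$. Hence $J_iu\in H^2(\tM)$.

The norm of $e^{isA}$ on $L^q$ is $e^{s(1/2-1/q)}$, and $(A^2+\sigma^2)^{-1}=\frac1{2\sigma}\int e^{-\sigma|s|}e^{isA}ds$. This operator is thus bounded on $L^q$ when $\sigma\ge\frac12$ and $1<q<\infty$. The first identity in \eqref{eq:int} holds if $R_1$ is the restriction to $M$ and
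\[ R_2=-\one_{0<r<r_0}(A^2+\tfrac14)^{-1}(A^2+\tfrac94)^{-1}\one_{0<r<r_0}.\]

Let $m=m_i$, so that $PJ_i-J_iP=-[P,m(A)\chi_h]$ in $M$. By \eqref{eq:P}, in the region $r\le4h^{1/2}$,
\[ h^{-1}P=hD_r^2+h^{-1}Q(0)-h^{-1}rS^*S+\OO_{H^2_h\to L^2}(1).\]
The operator $m(A)\,h[D_r^2,\chi_h]$ is bounded on $L^2$. Indeed, $h[D_r^2,\chi_h]=-2\partial_rr\,(h\chi_h'/r)+h\chi_h''$, the functions $h\chi_h'/r$ and $h\chi_h''$ are bounded, and $\partial_rr=iA+\frac12$. Lemma \ref{l:A} now gives, with $w=\chi_hu$,
\begin{equation}\label{eq:err}
h^{-1}(PJ_i-J_iP)u=G_0+h\,\partial_rn_1(A)\partial_rw+h^{-1}S^*r^{\frac12}n_2(A)r^{\frac12}Sw .
\end{equation}
Here $\|G_0\|_2\le C\|u\|_{H^2_h}$, and
\[ n_1(a)=m(a-i)-m(a+i),\qquad n_2(a)=m(a+\tfrac i2)-m(a-\tfrac i2)\]
are Schwartz functions. We use twice that $m$ is even. First, $n_1(-i/2)=m(3i/2)-m(i/2)=0$. So $n_1(A)\partial_rw$ vanishes at $r=0$, and we can integrate by parts in \eqref{eq:err} against any $v\in H^1(\tM)$ with no boundary term. Second, $n_2(0)=0$, so $n_2(a)/a$ is a Schwartz function. As $\tilde\chi_h=1$ on the relevant supports, \eqref{eq:err} equals $B^*B_iu$ with
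\[ B_iu=\Big(G_0,\ -h^{\frac12}\la A\ra n_1(A)\partial_rw,\ h^{-\frac12}\la A\ra^2A^{-1}n_2(A)r^{\frac12}Sw\Big).\]
The bound on $B_iu$ follows from \eqref{eq:sm1}.
\end{proof}

\section{$L^p$ estimates for quasimodes}\label{s:Lp}

In this section we prove Theorem \ref{th:1} and Corollary \ref{cor:1}. Throughout, $p=2(n+1)/(n-1)$, so that
\begin{equation}\label{eq:num}
\frac12-n\Big(\frac12-\frac1p\Big)=-\frac1p .
\end{equation}
Proposition \ref{p:int} reduces \eqref{eq:th1} to the following statement on the closed manifold.

\begin{prop}\label{p:src}
If $w\in H^2(\tM)$ and $(P-1)w=hB^*G$, then
\[ \|w\|_p\le Ch^{-1/p}(\|w\|_2+\|G\|).\]
\end{prop}

\begin{proof}
We normalize so that $\|w\|_2+\|G\|\le1$. By \eqref{eq:Bb}, $hB^*G=\OO(h^{1/2})$ in $H_h^{-1}$. If $\varphi\in\CIc(\RR)$ equals one near $1$, it follows that $(1-\varphi(P))w=\OO(h^{1/2})$ in $H^1_h$. This term is estimated by Sobolev embedding and \eqref{eq:num}.

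By a partition of unity it remains to estimate $Xw$, where $X$ is microlocalized to a small neighbourhood of a point of $\{|\xi|_g=1\}$. Choose coordinates $x=(x_1,x'')$ with $\partial_{\xi_1}|\xi|_g^2\ne0$ at that point. Near it, as in \cite[Sect.5]{KTZ},
\[ |\xi|_g^2-1=e(x,\xi)\big(\xi_1+a(x,\xi'')\big),\qquad e\ne0,\quad \det\partial^2_{\xi''}a\ne0,\]
with a real $a\in S(1)$. Let $\UU(t,s)$ now be the unitary propagator of $hD_{x_1}+a^w(x,hD_{x''})$. Let $X_0=X_0(x'',hD_{x''})$ have small compact microsupport and satisfy $X_0X=X+\OO(h^\infty)$. The Strichartz estimate of \cite[Proposition 4.3]{KTZ} states that for a short interval $I$ and $s\in I$,
\begin{equation}\label{eq:str}
\|X_0\UU(\cdot,s)f\|_{L^p(I\times\RR^{n-1})}\le Ch^{-1/p}\|f\|_2 .
\end{equation}
The calculus gives $(hD_{x_1}+a^w)X=X'(P-1)+\OO_{L^2\to L^2}(h)$, where $X'$ is microlocalized like $X$. We may assume that the kernels of $X$ and $X'$ are compactly supported in the part of the chart where $x_1$ is interior to $I$. By Duhamel's formula, modulo $\OO(h^\infty)$,
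\begin{equation}\label{eq:duh}
Xw(t)=i\int_{s\in I,\,s<t}X_0\UU(t,s)\big(X'B^*G+\OO_{L^2}(1)\big)(s)\,ds .
\end{equation}
By \eqref{eq:str} and Minkowski's inequality, any source which is bounded in $L^1(I;L^2)$ makes an acceptable contribution.

Write $G=(G_0,G_1,G_2)$. Let $g_1=\la A\ra^{-1}G_1$ and $g_2=A\la A\ra^{-2}G_2$, extended by zero to $r<0$. Then
\begin{equation}\label{eq:BG}
B^*G=\OO_{L^2}(1)-h^{1/2}\partial_r(\tilde\chi_hg_1)+S^*(r/h)^{1/2}\tilde\chi_hg_2 .
\end{equation}
The last two terms are supported in $0\le r\le Ch^{1/2}$. So we are done unless our point lies over $Y$, and then there are two cases.

\smallskip
\emph{Case 1: $\xi'=0$.} We take $x_1=r$ and show that $X'B^*G$ is bounded in $L^1_rL^2$. Put $\|g\|_*=\|g\|_2+\|\partial_r(rg)\|_2$, with norms over the whole collar. Then $\|\tilde\chi_hg_i\|_*\le C$. Suppose that $X''$ is compactly microlocalized in $\xi_r\ne0$. Then $X''=X'''hD_r+\OO(h)$ with $X'''$ bounded, and $[r/h,X'']$ is bounded. Hence
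\begin{equation}\label{eq:con}
\|X''(r/h)g\|_2+\|(r/h)X''g\|_2\le C\|g\|_* .
\end{equation}
With $X''=X'h\partial_r$ this gives
\[ \|X'h^{1/2}\partial_r(\tilde\chi_hg_1)\|_{L^1_rL^2}\le C\|\la r/h\ra X''\tilde\chi_hg_1\|_2\le C .\]
In the last term of \eqref{eq:BG} we write $(r/h)^{1/2}=(r/h)\la r/h\ra^{-1/2}+\OO(1)$. We apply \eqref{eq:con} with $X''=X'hd_{x'}^*$ and $g=\kappa^{1/2}\la r/h\ra^{-1/2}\tilde\chi_hg_2$. It shows that $X'$ applied to this term is bounded in $L^2$.

\smallskip
\emph{Case 2: $\xi'\ne0$.} We can now take $x_1$ to be a coordinate on $Y$. The functions of $A$ then act within the slices $x_1=s$. In the chart, \eqref{eq:B} gives
\[ B^*G=\mathcal B_0(x_1)G(x_1)+hD_{x_1}\big(\mathcal B_1(x_1)G(x_1)\big),\]
with $\mathcal B_j(s)=\OO(h^{-1/2}):L^2\to H_h^{-1}(\RR^{n-1})$. As $X'$ is compactly microlocalized,
\begin{equation}\label{eq:M}
\begin{gathered}
X'B^*G(s)=\int_I\mathcal M(s,s')G(s')ds',\\
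\|\mathcal M(s,s')\|_{L^2\to L^2}\le Ch^{-3/2}\la(s-s')/h\ra^{-3}.
\end{gathered}
\end{equation}
Fix $s_0\in I$ and $f\in L^2(\RR^{n-1})$, and let $v=(X')^*\UU(\cdot,s_0)f$. The factorization of the symbol shows that $N_1(v)\le C\|f\|_2$, so $\|Bv\|\le C\|f\|_2$ by \eqref{eq:Bb}. By duality,
\[ \Big\|\int_I\UU(s_0,s)X'B^*G(s)ds\Big\|_2\le C\|G\| \]
for every $G$. In view of \eqref{eq:str}, the operator with kernel
\[ K(t,s')=\int_IX_0\UU(t,s)\mathcal M(s,s')ds\]
is $\OO(h^{-1/p}):L^2(I;L^2)\to L^p(I;L^p)$. By Lemma \ref{l:CK} so is its truncation to $s'<t$.

In \eqref{eq:duh} the truncation is to $s<t$ instead. The difference involves only pairs $s,s'$ on opposite sides of $t$, and for these $|s-s'|\ge|t-s'|$. We use \eqref{eq:M} and $X_0=\OO(h^{-(n-1)(1/2-1/p)}):L^2\to L^p$. The norm of the difference in $L^p(\RR^{n-1})$ is then at most
\[ Ch^{-(n-1)(\frac12-\frac1p)-\frac12}\int\la(t-s')/h\ra^{-2}\|G(s')\|\,ds' .\]
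By Young's inequality the $L^p$ norm of this function of $t$ is $\OO(h^{1/2-n(1/2-1/p)})$. By \eqref{eq:num} this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1}]
By \eqref{eq:int}, $(P-1)J_iu=hB^*G$ with
\[ G=B_iu+\big(h^{-1}J_i(P-1)u,0,0\big),\qquad\|G\|\le CN_1(u).\]
Proposition \ref{p:src} gives $\|J_iu\|_p\le Ch^{-1/p}N_1(u)$. Since $u=R_1J_1u+R_2J_2u$, we obtain \eqref{eq:th1}.

Suppose now that the boundary is not concave. Then there is a short unit speed geodesic of $Y$, with parameter $s$, along which $\kappa=-\mu(s)<0$. In Fermi coordinates $(s,z)$ on $Y$, $z\in\RR^{n-2}$, we have $\gamma(0,\cdot)=\xi_s^2+|\xi_z|^2+\OO(|z|^2|\xi'|^2)$. Let $-z_0$ be a zero of $\Ai$ in the Dirichlet case and of $\Ai'$ in the Neumann case. Let $\phi'=z_0\mu^{2/3}/2$, let $0\ne a\in\CIc$, and put
\[ u=e^{i(s-h^{2/3}\phi(s))/h}\,a(s,h^{-1/2}z)\,\zeta(r)\Ai\big(\mu(s)^{1/3}h^{-2/3}r-z_0\big).\]
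Then $u\in\DD$. Acting on $u$, the operators $z$ and $hD_z$ have size $h^{1/2}$, $r$ has size $h^{2/3}$, and $hD_s=1-h^{2/3}\phi'+\OO(h)$. Modulo $\OO_{L^2}(h\|u\|_2)$ we therefore have
\[ Q(r)u=(1-2h^{2/3}\phi'+\mu r)u,\qquad (hD_r)^2u=(z_0\mu^{2/3}h^{2/3}-\mu r)u,\]
and so $(P-1)u=\OO_{L^2}(h\|u\|_2)$. The function $u$ is concentrated on a set of volume $h^{2/3+(n-2)/2}$. After normalization this gives \eqref{eq:gal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1}]
Assume (1), and let $h=1/\lambda$ and $u=\Pi_{[\lambda,\lambda+1]}u$. Then $N_1(u)\le C\|u\|_2$, and \eqref{eq:th1} is \eqref{eq:sogge} for $q=p$. Smaller $q$ follow by interpolation. Larger $q$ follow from \eqref{eq:heat} applied to $e^Pu$. This proves (2), which contains (3).

Assume (3) and let $u\in\DD$. By the Cauchy--Schwarz inequality,
\[ \sum_{j}\|\Pi_{[j,j+1)}u\|_2\le C\Big(\sum_j\la j-1/h\ra^2\|\Pi_{[j,j+1)}u\|_2^2\Big)^{1/2}\le CN_1(u).\]
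The part of $u$ with frequencies above $2/h$ is $\OO(hN_1(u))$ in $H^2_h$, hence $\OO(N_1(u))$ in $L^q$. Thus $\|u\|_q\le Ch^{-\sigma(q)}N_1(u)$. This excludes \eqref{eq:gal}, so (1) holds.
\end{proof}

\section{Strichartz estimates in the concave case}\label{s:St}

In this section we prove Theorem \ref{th:2} and Corollary \ref{cor:2}. We use the corresponding estimate on the closed manifold: for $\varphi\in\CIc((0,\infty))$ and exponents as in Theorem \ref{th:2},
\begin{equation}\label{eq:closed}
\|e^{\pm itP^{1/\ell}/h}\varphi(P)f\|_{L^p([0,1];L^q(\tM))}\le Ch^{\frac1p-n(\frac12-\frac1q)}\|f\|_2 .
\end{equation}
See \cite{BGT1} for $\ell=1$ and \cite{MSS} for $\ell=2$.

\begin{proof}[Proof of Theorem \ref{th:2}]
Let $\rho$ be a Schwartz function with $\rho\ge1$ on $[0,1]$ and $\supp\hat\rho\subset[-1,1]$. Put $u(t)=\rho(t)e^{itP^{1/\ell}/h}e^Pu_0$. It suffices to estimate
\[ e^{-P}u=e^{-P}R_1J_1u+e^{-P}R_2J_2u .\]
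The Fourier transform in time is $\hat u(\tau)=\hat\rho(\tau-P^{1/\ell}/h)e^Pu_0$. It vanishes unless $E=(h\tau)^\ell\in[\frac13,3]$, and $N_E(\hat u(\tau))\le C\|\hat u(\tau)\|_2$. By \eqref{eq:int} and Plancherel's theorem, $w=J_iu$ satisfies
\begin{equation}\label{eq:wt}
(P-(hD_t)^\ell)w=hB^*G,\qquad \|G\|_{L^2(\RR;L^2)}\le C\|u_0\|_2 .
\end{equation}
The same argument on $\tM$, using \eqref{eq:Bb}, shows that for $\varphi\in\CIc((\frac16,6))$
\begin{equation}\label{eq:kato}
\int_0^1\|Be^{\pm itP^{1/\ell}/h}\varphi(P)f\|^2dt\le C\|f\|_2^2 .
\end{equation}

Take such a $\varphi$ equal to one on $[\frac14,4]$. We have $hB^*=\OO(h^{1/2}):L^2\to H_h^{-1}$, so the Fourier transform of \eqref{eq:wt} gives $\|(1-\varphi(P))w\|_{L^2L^2}\le Ch^{1/2}\|u_0\|_2$. The time frequencies are $\OO(1/h)$, and Bernstein's inequality gives $\|(1-\varphi(P))w\|_{L^pL^2}\le Ch^{1/p}\|u_0\|_2$. By \eqref{eq:heat}, $e^{-P}R_i(1-\varphi(P))w$ satisfies the bound \eqref{eq:th2}.

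Since $e^{-P}R_i$ is bounded on $L^q$, it remains to estimate $\varphi(P)w$. Both $w(0)$ and $hD_tw(0)$ are $\OO_{L^2}(\|u_0\|_2)$. By Duhamel's formula, $\varphi(P)w$ is a sum of free solutions, to which \eqref{eq:closed} applies, and of at most two terms
\[ \int_0^te^{\pm i(t-s)P^{1/\ell}/h}\varphi_\pm(P)B^*G(s)\,ds,\qquad\varphi_\pm\in\CIc((\tfrac16,6)).\]
If the integral is taken over $[0,1]$, the required bound follows from \eqref{eq:closed} and the dual of \eqref{eq:kato}. As $p>2$, Lemma \ref{l:CK} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:2}]
We follow the standard scheme of \cite{ST,Iv}. Let $u=e^{it\Delta_D}u_0$, and let $\theta\in\CIc(\RR^n)$ equal one near the obstacle. A convex obstacle is nontrapping. The local smoothing estimate of \cite{BGT2} then states that, for every such cutoff,
\[ \|\theta u\|_{L^2(\RR;H_D^{1/2})}\le C\|u_0\|_2 ,\]
where $H^s_D$ is the Dirichlet Sobolev scale. Applied with a larger cutoff, it also bounds $F=[\Delta,\theta]u$ in $L^2(\RR;H^{-1/2})$.

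The function $(1-\theta)u$ solves the Schr\"odinger equation on $\RR^n$ with the compactly supported source $-F$. It is bounded in $L^pL^q$ by the free Strichartz estimate, the dual of the free local smoothing estimate, and Lemma \ref{l:CK}.

We regard $v=\theta u$ as a function on $M$, a large flat torus with the interior of the obstacle removed. Its boundary is concave, and $(i\partial_t+\Delta)v=F$. Let $v_h$ and $F_h$, $h^2\in2^{\ZZ}$, be the Littlewood--Paley pieces defined by the Dirichlet Laplacian of $M$. On an interval $I$ of length $h$ we apply Theorem \ref{th:2}, with time rescaled, and Duhamel's formula starting from a minimum point of $\|v_h(t)\|_2$. This gives
\[ \|v_h\|^2_{L^p(I;L^q)}\le C\big(h^{-1}\|v_h\|^2_{L^2(I;L^2)}+h\|F_h\|^2_{L^2(I;L^2)}\big).\]
For the finitely many nonzero pieces with $h$ not small, the same bound follows from Sobolev embedding. We sum over a partition of $\RR$ into such intervals, using $p\ge2$. We then sum over $h$, using the inequality $\|v\|_q^2\le C\sum_h\|v_h\|_q^2$ for $2\le q<\infty$ \cite{IP}. The result is
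\[ \|v\|^2_{L^pL^q}\le C\big(\|v\|^2_{L^2H_D^{1/2}}+\|F\|^2_{L^2H_D^{-1/2}}\big)\le C\|u_0\|_2^2 .\qedhere\]
\end{proof}

\end{document}
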